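\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}

\title{Birational atlases on manifolds of dimension four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed orientable smooth $4$-manifold has an atlas
whose coordinate changes are birational transformations. We prove the
same for every closed $5$-manifold which is spin$^c$ or has trivial
first homology. An explicit local model reduces the problem to a
question about the stable tangent bundle, and the twenty-seven lines
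on a complex cubic surface are used to answer that question.
\end{abstract}

\section{Introduction}
How simple can the coordinate changes of a manifold be made? They can
always be taken real analytic, and by a theorem of Nash \cite{Na} they
can be taken algebraic on a closed manifold. If we ask for polynomial
automorphisms, analytic continuation of one chart shows that there is
no closed simply connected example of positive dimension. If we ask
for projective or M\"obius transformations, the same argument leaves
only the spheres. Birational transformations include all three of
these classes, and for them the argument breaks down because of their
points of indeterminacy. The question whether every manifold has an
atlas of this kind is usually attributed to Gromov; see \cite{DG} for
the setting of geometric structures to which it belongs.

The classical geometries answer the question for surfaces. In
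dimension three, Kwon and Sullivan \cite{KS} used the geometrization
theorem to construct atlases on closed oriented prime manifolds from
M\"obius and affine transformations. The holomorphic analogue was
studied by Dloussky \cite{Dl} and Zhao \cite{Zh}. There it has a
negative answer, for example on a nonprojective K3 surface \cite{Dl}.
Further real examples come from varieties which are uniformly rational
in the sense of \cite{Gr}. We know of no general existence theorem in
the literature in any dimension greater than three.

In this paper we answer the question for closed orientable manifolds
of dimension four: \emph{every closed orientable $4$-manifold has a
birational atlas} (Theorem \ref{four}). There is no restriction on the
fundamental group or on the smooth structure. In dimension five we
show that \emph{a closed manifold has a birational atlas if it is
spin$^c$ or if its first homology vanishes} (Theorem \ref{five}). In
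particular all closed simply connected manifolds of these two
dimensions have birational atlases. We do not settle the question for
the remaining manifolds of dimension four and five, nor in general in
higher dimensions.

The proof has a geometric half and a homotopical half. Immersion
theory gives an atlas on the complement of a ball, and to fill in the
ball one must be able to move its boundary backwards while the
manifold keeps growing. Po\'enaru \cite{Po} did this at the cost of
folds. We first do it at the cost of branching, by the bubbling
operation familiar from complex projective structures \cite{GKM}. We
then remove the branching by a Dehn surgery which is birational and
does not change the manifold. Surgeries of this type were used by
Benedetti and Marin \cite{BM} and by Koll\'ar \cite{Ko} in their work
on the Nash conjecture for threefolds.

What remains is to assemble the tangent bundle from tangent bundles of
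rational varieties. The difficulty is to prescribe the first
Pontryagin class independently of the second Stiefel--Whitney class.
For the K3 surface, say, we need $w_2=0$ and $p_1=-48$, while a complex
rational surface with $w_2=0$ has $p_1=0$. We use a cubic surface
together with all of its twenty-seven blow-downs. The blow-downs kill
enough of the third homotopy group of the surface to reduce the problem
to one quadratic equation in $H^2$, and this equation can always be
solved.

In section 2 we define birational structures and birational bundles.
The local model is constructed in section 3. In section 4 we use it to
pass from bundles to atlases. In section 5 we study the cubic surface,
and in section 6 we prove the two existence theorems. The appendix
contains a real form of the Anders\'en--Lempert approximation theorem.

\section{Birational Structures And Birational Bundles}
Throughout this paper manifolds are smooth and Hausdorff, and homology
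and cohomology have coefficients in $\Z$ unless others are indicated.

\begin{definition}
A diffeomorphism between open subsets of $\R^n$ is birational if near
each point it agrees with a birational transformation of $\R^n$,
wherever the latter is defined. A birational atlas on a manifold is a
smooth atlas with birational coordinate changes. A birational
structure is a maximal birational atlas, and a birational manifold is
a manifold with such a structure. A (local) isomorphism of birational
manifolds is a (local) diffeomorphism which is birational in charts.
\end{definition}

A rational function which extends smoothly over a point is a Nash
function there \cite[Chapter 8]{BCR}. It is then regular at that
point, since a local ring of $\R^n$ is the intersection of its
fraction field with its completion. Thus the coordinate changes and
their inverses are locally quotients of polynomials with nonvanishing
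denominators.

A local diffeomorphism into a birational manifold induces a birational
structure on its source. A structure on a manifold with boundary or
corners means a structure on a slightly larger open manifold.

Products of birational manifolds are birational. The sphere $S^n$ is
birational by stereographic projection. A complex surface obtained
from $\CP^2$ or $\CP^1\times\CP^1$ by blowing up points is covered by
holomorphic charts which are birational over $\C$, and so it is a
birational $4$-manifold. A complex birational map between two such
surfaces is a local isomorphism wherever it is a local biholomorphism.

We need the following special kind of Haefliger cocycle \cite{Ha}.

\begin{definition}
A birational cocycle of rank $n$ on a space $V$ consists of
\begin{enumerate}
\item a finite open cover $\{V_a\}$ of $V$ in which no three members
meet;
\item birational $n$-manifolds $Q_a$ and continuous maps
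$f_a:V_a\to Q_a$;
\item whenever $V_a\cap V_b\neq\emptyset$ and $a\ne b$, an isomorphism
$g_{ab}=g_{ba}^{-1}$ from an open subset of $Q_b$ to an open subset of
$Q_a$ such that $f_a=g_{ab}f_b$ on $V_a\cap V_b$.
\end{enumerate}
The differentials of the $g_{ab}$ glue the bundles $f_a^*TQ_a$ to a
vector bundle on $V$. A bundle isomorphic to one of this form is
called a birational bundle.
\end{definition}

\begin{proposition}\label{formal}
\begin{enumerate}
\item If $\xi$ is birational, so are $\xi\oplus\R$ and all pullbacks
of $\xi$.
\item A bundle on a wedge $V\vee V'$ of finite complexes is birational
if its restrictions to $V$ and $V'$ are.
\item Let $M$ be a closed connected orientable $n$-manifold. If $TM$
is stably isomorphic to a birational bundle $\xi$ of rank $n$, then
$TM$ is birational.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Replace $Q_a$ by $Q_a\times\R$, or pull back the cocycle.

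(2) Join the base points of $V$ and $V'$ by an interval $[0,1]$.
Enlarge one member $V_a$ containing $0$ by $[0,\frac23)$, and the other
one, if there is one, by $[0,\frac14)$. Do the symmetric thing at $1$,
and extend all maps to be constant along the interval. On
$(\frac13,\frac23)$ we need an isomorphism between neighborhoods of two
given points of two birational manifolds. An affine map in charts
provides one, with any prescribed differential.

(3) The oriented bundles $TM\oplus\R$ and $\xi\oplus\R$ are isomorphic.
Hence $TM$ and $\xi$ are given by two lifts of one map through the
fibration $S^n\to BSO(n)\to BSO(n+1)$. After a homotopy the lifts agree
outside a ball, and on the ball they differ by an element
$d\in\pi_n(S^n)$. The inclusion of the fibre classifies $TS^n$. So $TM$
is the pullback of $\xi\vee TS^n$ by the map $M\to M\vee S^n$ which
pinches off a sphere and maps it with degree $d$. Now apply (1) and
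(2).
\end{proof}

\section{A Local Model}
Let $n\geq4$ and $k=n-3$. We write $\R^n=\R^{n-2}\times\C$ with
coordinates $(x,w)$, and $\R^3=\R\times\C$ with coordinates $(s,w)$.
Let $H\subset\R^3\subset S^3=\R^3\cup\{\infty\}$ be the half space
$s>0$. The map
$$\pi:S^k\times\R^3\longrightarrow\R^n,\qquad
\pi(\theta,s,w)=(s\theta,w)$$
sends $S^k\times H$ diffeomorphically onto $\{x\neq0\}$.

\begin{lemma}\label{product}
There is a birational structure on $S^k\times S^3$ for which $\pi$ is
a local isomorphism on $S^k\times H$.
\end{lemma}

\begin{proof}
On the part of $S^k\times\R^3$ where $\pm\theta_i>0$, use the
coordinates $s\theta_i$, $w$ and $\theta_j/\theta_i$ for $j\neq i$.
Where $s\ne0$ these are the functions $x_i$, $w$ and $x_j/x_i$ composed
with $\pi$. Near $S^k\times\{\infty\}$ compose these charts with the
inversion of $\R^3$, which corresponds under $\pi$ to the inversion of
$\R^n$. On a dense open set every chart is the composition of $\pi$
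with a birational transformation. So the coordinate changes are
birational.
\end{proof}

From now on $S^k\times S^3$ carries this structure.

\subsection{Twists Along Round Circles}
\begin{definition}
A diffeomorphism $\varphi$ between open subsets of $H$ is admissible
if $\mathrm{id}_{S^k}\times\varphi$ is an isomorphism.
\end{definition}

An inversion in a sphere centered on the plane $s=0$ is admissible,
since it corresponds to an inversion of $\R^n$. Hence all isometries of
the hyperbolic space $H$ are admissible. For a horizontal circle
$C=\{s=a,\ |w|=b\}$ with $a,b>0$, put
$$A_C(s,w)=(s,\,w\,p/\bar p),\qquad p=(s^2-a^2)+i(|w|^2-b^2).$$
This is a diffeomorphism of $H-C$ which preserves $p$. It is
admissible because $p$ is a polynomial in $|x|^2$ and $|w|^2$, and the
inverse is obtained by interchanging $p$ and $\bar p$. It preserves
the small tori $|p|=\text{const}$ around $C$. On their homology it acts
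by
$$\mu\longmapsto\mu+2\lambda,\qquad\lambda\longmapsto\lambda,$$
where $\mu$ and $\lambda$ are a suitably oriented meridian and
longitude. By a longitude we always mean one which has linking number
zero with the knot. Every round circle in $H$ is a hyperbolic circle,
and so it is the image of a horizontal circle under an isometry. By
conjugation we obtain a twist $A_C$ with the same properties for every
round circle $C\subset H$.

\begin{lemma}\label{twist}
There are unknotted circles $C_1,C_2\subset H$, arbitrarily small open
tubular neighborhoods $N_1,N_2$ of them, and an admissible
diffeomorphism
$$\Psi:N_2-C_2\longrightarrow N_1-C_1$$
which carries the end at $C_2$ to the end at $C_1$, and carries the
meridian $\mu_2$ to a class of the form $\pm3\mu_1\pm2\lambda_1$.
\end{lemma}

\begin{proof}
Fix a horizontal circle $C$. Let $C_2$ be a small round meridian of
$C$, and let $C_1=A_C(C_2)$. In $H-C$ the circle $C_2$ is isotopic to
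the curve $\mu$ on a torus $|p|=\text{const}$. So $C_1$ is isotopic to
the curve $\mu+2\lambda$ on that torus. This is a torus knot of type
$(2,1)$, hence unknotted. The framing given by the torus has linking
number $0$ on the first curve and $\pm2$ on the second. Therefore,
with suitable orientations, $A_C$ sends $\mu_2$ to $\mu_1$ and
$\lambda_2$ to $\lambda_1+2\epsilon\mu_1$, where $\epsilon=\pm1$.

One of the two maps $A_{C_2}^{\pm1}$ sends $\mu_2$ to
$\mu_2-2\epsilon\lambda_2$. Let $\Psi$ be this map followed by $A_C$.
Let $N_2$ be a small tube around $C_2$ preserved by $A_{C_2}$, and let
$N_1=A_C(N_2)$. Then
$$\Psi_*\mu_2=\mu_1-2\epsilon(\lambda_1+2\epsilon\mu_1)
=-3\mu_1-2\epsilon\lambda_1.$$
\end{proof}

\subsection{The Backward Step}
Write $w=y+it$ and $z=(s-3,y)$, so that $(z,t)$ are coordinates on
$\R^3$. Let $D$ be the disc $|z|\leq2$. We identify $S^k\times D$ by
$\pi$ with a subset $T$ of the hyperplane $\R^{n-1}=\{t=0\}$, and write
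$\R^n=\R^{n-1}\times\R$. The set $T$ lies in the ball of radius $5$.
Let $T^0\subset T$ be the open subset $|z|<\frac12$.

\begin{definition}
Let $0<\delta<1$ and $m(z)=\min(0,|z|^2-1)$. A $\delta$-profile is a
smooth function $v$ on $D$ such that $m<v\leq\delta$ everywhere,
$v=\delta$ for $|z|\geq\frac32$, and $v\leq-\frac12$ for
$|z|\leq\frac12$. We also regard $v$ as a function on $T$.
\end{definition}

Profiles exist for every $\delta$. The next proposition produces a
product region whose bottom is the graph of $-\delta$ and whose top is
the graph of $v$, although for small $\delta$ the second graph lies
below the first over $T^0$.

\begin{proposition}\label{model}
There is a diffeomorphism $E$ of $\R^n$ with the following property.
For every $\delta$-profile $v$ there is a birational structure on
$T\times[0,1]$ which near the boundary is induced by $E\circ j$. Here
$j$ is a local diffeomorphism from a neighborhood of
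$\partial(T\times[0,1])$ to $\R^n$ such that
\begin{enumerate}
\item $j(q,0)=(q,-\delta)$ and $j(q,1)=(q,v(q))$;
\item along both faces $j$ sends $\partial/\partial\tau$ to the upper
side of the graph, where $\tau$ is the coordinate on $[0,1]$;
\item $j(q,\tau)=(q,(2\tau-1)\delta)$ near $\partial T\times[0,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Step 1: a branched ball. Let $\Delta=\{|z|\leq1,\ t=0\}$ and
$C_0=\partial\Delta$. Let $L=\{|z|\leq1,\ m(z)\leq t\leq0\}$. The
boundary of $L$ consists of $\Delta$ and a lower disc $\Delta'$.
Consider four $3$-balls:
\begin{itemize}
\item $K_1=D\times[-\delta,0]$;
\item $K_2$, the sphere $S^3$ cut open along $\Delta$;
\item $K_3=S^3-\operatorname{int}L$;
\item $K_4=\{z\in D,\ m(z)\leq t\leq v(z)\}$.
\end{itemize}
Glue $\Delta\subset K_1$ to the face of $K_2$ which is approached from
above. Glue the other face of $K_2$ to $\Delta\subset K_3$. Glue the
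bottom of $K_4$ to the disc formed by $\Delta'\subset K_3$ and the
annulus $\{1\leq|z|\leq2,\ t=0\}\subset K_1$. At each stage a ball is
attached along a disc, so the result $K$ is homeomorphic to a ball.

The four copies of $C_0$ become one circle $\widetilde C$ in the
interior of $K$. It is unknotted, as it bounds $\Delta$. The natural
map $d:K\to S^3$ is a local homeomorphism away from $\widetilde C$,
because along each glued face the two pieces lie on opposite sides. We
use $d$ to make $K-\widetilde C$ a smooth manifold with corners. If
$\alpha$ is the angle of $L$ along $C_0$, the total angle around
$\widetilde C$ is
$$\pi+2\pi+(2\pi-\alpha)+(\pi+\alpha)=6\pi.$$
So a punctured neighborhood of $\widetilde C$ is a connected triple
cover of a punctured neighborhood of $C_0$. The meridian
$\widetilde\mu$ of $\widetilde C$ covers the meridian of $C_0$ three
times. The longitude $\widetilde\lambda$, which lies in $\Delta$,
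covers the longitude of $C_0$ once.

Step 2: removing the branching. Take $C_1$, $C_2$ and $\Psi$ from Lemma
\ref{twist}. Since $C_1$ is unknotted, there is a diffeomorphism $e$ of
$S^3$, supported in a compact subset of $H$, with $e(C_0)=C_1$. Let $E$
be the diffeomorphism of $\R^n$ which corresponds to
$\mathrm{id}\times e$ on $S^k\times H$ and is the identity near $x=0$.
It does not depend on $v$.

For small $N_1$, the map $ed$ makes a punctured neighborhood of
$\widetilde C$ into the covering of $N_1-C_1$ which belongs to the
subgroup $\langle3\mu_1,\lambda_1\rangle$. This subgroup contains
$\Psi_*\mu_2$. Hence the triple covering $\Psi^{-1}ed$ of $N_2-C_2$
extends to an unbranched covering $\widetilde N_2\to N_2$. Put
$$K'=(K-\widetilde C)\cup\widetilde N_2.$$
Give $S^k\times(K-\widetilde C)$ the structure induced by
$\mathrm{id}\times ed$, and give $S^k\times\widetilde N_2$ the
structure induced from $S^k\times N_2$. They agree on the overlap
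since $\Psi$ is admissible. So $S^k\times K'$ is a birational manifold.

Step 3: the shape of $K'$. The smooth manifold $K'$ is obtained from
the ball $K$ by Dehn surgery on the unknot $\widetilde C$ with slope
$\widetilde\mu\pm2\widetilde\lambda$. Such a surgery is undone by
twisting along a spanning disc, so $K'$ is again homeomorphic to a
ball. Its boundary consists of the graphs of $-\delta$ and $v$ over $D$
and the side $\partial D\times[-\delta,\delta]$. The $3$-ball has a
unique smooth structure, and every diffeomorphism of its boundary
extends over it \cite{Mu}. Hence there is a diffeomorphism
$D\times[0,1]\to K'$ which parametrizes the bottom and the top by $z$,
and equals $(z,\tau)\mapsto(z,(2\tau-1)\delta)$ near the side. It
identifies $T\times[0,1]$ with $S^k\times K'$. Near the boundary $d$
takes values in $H$, and $j=\pi\circ(\mathrm{id}\times d)$ has the
required properties.
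\end{proof}

\section{From Bundles To Atlases}
We continue to assume $n\geq4$.

\subsection{Realizing Regular Homotopies}
Let $Q$ be a birational $n$-manifold and $\Sigma$ a closed
$(n-1)$-manifold. All immersions $\Sigma\to Q$ in this subsection are
co-oriented.

\begin{definition}
We write $\iota_0\prec\iota_1$ if there is a birational structure on
$\Sigma\times[0,1]$ which, for $i=0,1$, is induced near
$\Sigma\times\{i\}$ by a local diffeomorphism to $Q$ that extends
$\iota_i$ and sends $\partial/\partial\tau$ to the positive side.
\end{definition}

Two local diffeomorphisms which extend the same co-oriented immersion
differ by the germ of a diffeomorphism fixing $\Sigma$. So cylinders
can be glued, and $\prec$ is transitive. The relation is unchanged if
either immersion is composed with a diffeomorphism of $\Sigma$ isotopic
to the identity.

A collar is a local diffeomorphism $F:\Sigma\times\R\to Q$. For a smooth
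function $u$ on $\Sigma$ put $F_u(q)=F(q,u(q))$, co-oriented upwards.
The region between two graphs shows that
\begin{equation}\label{forward}
F_u\prec F_v\quad\text{if }u<v.
\end{equation}
An immersion which is $C^1$-close to $F_u$ has the form
$F_{u'}\circ\alpha$, where $u'$ is close to $u$ and $\alpha$ is isotopic
to the identity.

\begin{lemma}\label{step}
Let $B\subset\Sigma$ be a closed ball, identified with the ball of
radius $6$ in $\R^{n-1}$. Let $F$ be a collar which embeds
$B\times[-2,2]$ in the domain of a chart $\psi$ of $Q$. Let $v$ be a
$\delta$-profile, extended by $\delta$ from $T\subset B$ to $\Sigma$.
Then $F_{-2\delta}\prec F_{v+\delta}$.
\end{lemma}

\begin{proof}
By the disc theorem \cite{Pa}, the embedding $\psi F$ of
$B\times[-2,2]$ extends to a diffeomorphism $G$ of $\R^n$. By
Proposition \ref{approx} there is a birational polynomial map $R$ which
is $C^1$-close to $GE^{-1}$ on $E(B\times[-2,2])$. Cutting off
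$G^{-1}RE$, we get a compactly supported diffeomorphism $\kappa$ of
$\Sigma\times\R$, as $C^1$-close to the identity as we wish, such that
the collar $F'=F\kappa$ satisfies
$$\psi F'=RE\quad\text{near }T\times[-1,1].$$
Thus $F'$ and $E$ induce the same structure there.

Over $T$ give $\Sigma\times[0,1]$ the structure of Proposition
\ref{model}. Over the rest of $\Sigma$ use the structure induced by
$(q,\tau)\mapsto F'(q,(2\tau-1)\delta)$. The two agree near
$\partial T\times[0,1]$, and they show that $F'_{-\delta}\prec F'_v$.
If $\kappa$ is close enough to the identity, then \eqref{forward} gives
$F_{-2\delta}\prec F'_{-\delta}$ and $F'_v\prec F_{v+\delta}$.
\end{proof}

\begin{proposition}\label{regular}
If $\iota_0$ and $\iota_1$ are regularly homotopic as co-oriented
immersions, then $\iota_0\prec\iota_1$.
\end{proposition}

\begin{proof}
Let $F$ be a collar and $J$ a compact interval. By compactness there
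are $\eta>0$ and parametrized balls $B_1,\dots,B_N\subset\Sigma$ such
that the corresponding sets $T_i^0$ cover $\Sigma$, and $F$ embeds
$B_i\times[a-\eta,a+\eta]$ in a chart for all $i$ and all $a\in J$. Put
$h=\eta/(N+2)$ and $\delta=1/(32N)$. Let $v_i$ be a $\delta$-profile
placed in $B_i$ and extended by $\delta$. For $a\in J$ define
$$u_0=a,\qquad u_i=u_{i-1}+h(v_i+3\delta).$$
Then $|u_i-a|\leq ih$. So Lemma \ref{step} applies to $B_i$ and the
collar $(q,t)\mapsto F(q,u_{i-1}(q)+h(t+2\delta))$, and it gives
$F_{u_{i-1}}\prec F_{u_i}$. Every point lies in some $T_i^0$, and hence
$$u_N\leq a-\tfrac12h+4N\delta h<a-\tfrac14h.$$
Therefore $F_a\prec F_{a-h/4}$ for all $a\in J$. By iteration and
\eqref{forward}, we obtain $F_u\prec F_v$ for all smooth $u$ and $v$.

Now let $\iota_r$, $0\le r\le1$, be a regular homotopy. Each $\iota_r$
extends to a collar, and for $r'$ near $r$ the immersion $\iota_{r'}$
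is a reparametrized graph in this collar. So $\iota_r\prec\iota_{r'}$
and $\iota_{r'}\prec\iota_r$. The result follows by transitivity.
\end{proof}

\subsection{The Extension Theorem}
A formal immersion between $n$-manifolds $N$ and $Q$ is a bundle map
$TN\to TQ$ which is an isomorphism on each fibre. We use Hirsch's
theorem in the following form (\cite{Hi}, \cite[Chapter 7]{EM}). Let
$A\subset N$ be a closed subset which is a submanifold of codimension
zero, possibly empty, such that no component of $N-A$ has compact
closure. Then a formal immersion which is the differential of an
immersion near $A$ is homotopic, relative to $A$, to the differential
of an immersion. If $N$ has no compact component, two immersions with
homotopic differentials are regularly homotopic.

\begin{lemma}\label{fill}
Let $N$ be a compact connected $n$-manifold and $Q$ a birational
$n$-manifold. Suppose that a formal immersion $TN\to TQ$ is the
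differential of an immersion $f$ near $\partial N$. Then $N$ has a
birational structure which is induced by $f$ near $\partial N$.
\end{lemma}

\begin{proof}
Let $B$ be a closed ball in the interior of $N$. Apply Hirsch's theorem
to the complement of its center. This extends $f$ to an immersion of a
neighborhood of $N-\operatorname{int}B$, whose differential extends to
a formal immersion of $B$. Since $B$ is contractible, this formal
immersion is homotopic to the differential of an embedding $f':B\to Q$.
So $f$ and $f'$ are regularly homotopic on a neighborhood of
$\partial B$. Co-orient $\partial B$ towards the interior of $B$. By
Proposition \ref{regular} we have
$f|_{\partial B}\prec f'|_{\partial B}$. Insert the resulting cylinder
between $N-\operatorname{int}B$, with the structure induced by $f$, and
$B$, with the structure induced by $f'$. The union is diffeomorphic to
$N$ by a map which is the identity near $\partial N$.
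\end{proof}

\begin{theorem}\label{extension}
Let $M$ be a closed connected orientable manifold of dimension
$n\geq4$. If $TM$ is stably isomorphic to a birational bundle of rank
$n$, then $M$ has a birational atlas.
\end{theorem}

\begin{proof}
By Proposition \ref{formal}, $TM$ is the bundle of a cocycle
$(V_a,f_a,g_{ab})$. So the maps $f_a$ are covered by formal immersions
which correspond under the $dg_{ab}$. Take a smooth partition of unity
$\{\rho_a\}$ subordinate to the cover. For $a<b$ choose a regular value
in $(0,1)$ of $\rho_a$ on $V_a\cap V_b$, and let $\Sigma_{ab}$ be the
level set. Since no three members meet, the $\Sigma_{ab}$ are disjoint
closed hypersurfaces. They cut $M$ into compact pieces
$N_a\subset V_a$.

Apply Hirsch's theorem to an open tubular neighborhood of
$\Sigma_{ab}$, with the domain of $g_{ab}$ as target. Cut off the
homotopy outside a smaller neighborhood, and transport it to $Q_a$ by
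$g_{ab}$. We may thus assume that near $\Sigma_{ab}$ the formal
immersions are the differentials of immersions $f_b$ and
$f_a=g_{ab}f_b$. These induce the same birational structure. Lemma
\ref{fill} extends it over every component of every $N_a$.
\end{proof}

\section{The Twenty-Seven Lines}
Let $S$ be a smooth complex cubic surface, presented as the blow-up of
$\CP^2$ at six points. Let $h,e_1,\dots,e_6$ be the usual basis of
$H_2(S)$. The lines on $S$ have the classes
$$e_i,\qquad \ell_{ij}=h-e_i-e_j,\qquad q_i=2h-\sum_{j\neq i}e_j.$$
Contracting a line $\ell$ gives a surface $S_\ell$, which is a blow-up
of $\CP^2$ at five points. Let $B_\ell\subset S_\ell$ be a small closed
ball around the image of $\ell$, and let $D_\ell\subset S$ be its
preimage.

\begin{definition}
Let $Y$ be the complex obtained from $S$ by attaching, for each of the
twenty-seven lines, a copy of $B_\ell$ along
$\partial B_\ell=\partial D_\ell$. Let $\xi$ be the complex vector
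bundle of rank two on $Y$ obtained by gluing $TS$ to the bundles
$TB_\ell$.
\end{definition}

The real bundle $\xi$ is birational. Indeed, cover $Y$ by the
twenty-seven open cells and by one neighborhood of $S$ which retracts
to $S$. Map that neighborhood to $S$ by the retraction. Map each open
cell to $S_\ell$ by a map which collapses its outer collar to
$\partial B_\ell$. The transition maps are the isomorphisms
$S-\ell\cong S_\ell-\{\text{point}\}$.

The space $Y$ is simply connected and $H^2(Y)=H^2(S)$. Let
$a,x_1,\dots,x_6\in H^2(Y)$ be the Poincar\'e duals in $S$ of
$h,e_1,\dots,e_6$. For any seven classes of degree two with these names
we put
$$X=\sum x_i,\qquad \gamma=3a-X,\qquad
\Phi=\gamma^2-4a^2+4\sum x_i^2 .$$

The group $H_4(Y)$ has a basis consisting of $[S]$ and the cycles
$Z_\ell=D_\ell\cup B_\ell\cong\overline{\CP^2}$. The cup product form of
$[S]$ is the intersection form $I$. That of $Z_\ell$ is
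$-\ell\otimes\ell$, where
$(\ell\otimes\ell)(y,y')=\langle y,\ell\rangle\langle y',\ell\rangle$.

\begin{proposition}\label{classes}
We have $c_1(\xi)=\gamma$ and $5p_1(\xi)=3\Phi$.
\end{proposition}

\begin{proof}
The first formula holds on $S$. Since $H^4(Y)$ is free, we may check
the second on the basis of $H_4(Y)$. On $[S]$ we have
$p_1=3\sigma(S)=-15$ and $\Phi=3-4-24=-25$. The cycle $[S]-Z_\ell$ is
$S_\ell$, on which $\xi$ is the tangent bundle and $p_1=-12$. So
$p_1=-3$ on $Z_\ell$. On $Z_\ell$ we also have $\gamma^2=-1$ and
$a^2-\sum x_i^2=-\ell\cdot\ell=1$. Hence $\Phi=-5$ there.
\end{proof}

\begin{proposition}\label{lift}
Let $V$ be a connected finite complex of dimension four with exactly
one $4$-cell, and suppose that $H^4(V)=\Z$. Let
$a,x_1,\dots,x_6\in H^2(V)$ satisfy
$$x_i^2\equiv\gamma x_i \pmod 2\quad(1\le i\le6),\qquad
\Phi\equiv0\pmod 5 .$$
Then there is a map $V\to Y$ which pulls the seven classes of $Y$ back
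to the given ones.
\end{proposition}

\begin{proof}
Up to homotopy $Y$ is obtained from a wedge $W$ of seven $2$-spheres by
attaching $4$-cells. We use Whitehead's description of $\pi_3(W)$: the
map which sends $\beta$ to the cup product form of $W\cup_\beta e^4$ is
an isomorphism onto the group of integral symmetric bilinear forms on
$H^2(W)$ (see \cite[Chapter V]{MH}). So the kernel of
$\pi_3(W)\to\pi_3(Y)$ is the group $\Lambda$ generated by $I$ and the
twenty-seven forms $\ell\otimes\ell$.

The map $W\to K(\Z^7,2)$ is $3$-connected. Hence the given classes are
induced by a map from the $3$-skeleton of $V$ to $W$. By naturality,
the attaching map of the $4$-cell goes to the form whose entries are
the products of the given classes in $H^4(V)$. It suffices to show that
this form lies in $\Lambda$.

The forms $e_i\otimes e_i$ and $h\otimes h=I+\sum e_i\otimes e_i$
generate all diagonal matrices, so only the entries off the diagonal
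matter. We seek integers $m_{ij}=m_{ji}$ and $n_i$ such that
$$\sum_{i<j}m_{ij}\,\ell_{ij}\otimes\ell_{ij}
+\sum_i n_i\,q_i\otimes q_i$$
has the required entries. With $N=\sum n_i$, the equations are
$$x_ix_j=m_{ij}+N-n_i-n_j,\qquad
ax_i=\sum_{j\neq i}m_{ij}+2(N-n_i).$$
Use the first set to define the $m_{ij}$. Then
$\sum_{j\ne i}m_{ij}=x_i(X-x_i)-4(N-n_i)$, and the second set becomes
$$2(N-n_i)=x_i(X-a-x_i).$$
The right side is even by the first hypothesis. Call it $2r_i$. Since
$$2\sum r_i=X^2-aX-\sum x_i^2\equiv
5a^2-6aX+X^2+4\sum x_i^2=\Phi\pmod5,$$
the number $N=\frac15\sum r_i$ is an integer. The integers $n_i=N-r_i$
have sum $N$ and solve the equations.
\end{proof}

In rank five the same construction gives a birational bundle on a
sphere with nonzero Pontryagin class. The reason is that $TS^2$ becomes
trivial after adding a line.

\begin{proposition}\label{sphere}
There is a birational bundle $\zeta$ of rank five on $S^4$ with
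$\langle p_1(\zeta),[S^4]\rangle=\pm24$.
\end{proposition}

\begin{proof}
The pencils of lines through the first two blown up points define a
birational morphism $S\to\CP^1\times\CP^1=S^2\times S^2$. It is an
isomorphism over the complement of five points. We may choose the
coordinates so that the curve $\Gamma_1=S^2\times\{v_0\}$ and the
diagonal $\Gamma_2$ avoid these points. We regard both as curves in
$S$, parametrized by the first factor. Their classes are $h-e_1$ and
$2h-e_1-e_2$.

Let $\beta:S^3\to S^2$ have Hopf invariant $10$, and let
$V=S^2\cup_\beta e^4$. The generator $g\in H^2(V)$ has $g^2=10$. The
inclusions of the two curves correspond to the classes
$$a=x_1=g\qquad\text{and}\qquad a=2g,\quad x_1=x_2=g,$$
the other $x_i$ being zero. For these $\Phi=40$ and $\Phi=80$
respectively, and all products are even. By Proposition \ref{lift} the
inclusions extend to maps $f_1,f_2:V\to Y$. By Proposition
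\ref{classes} the Pontryagin numbers of $f_1^*\xi$ and $f_2^*\xi$ are
$24$ and $48$.

Let $\rho$ be the stereographic projection of $S^2$ from $-v_0$.
Consider the two rational maps from $S^2\times S^2\times\R$ to
$S^2\times\R^3$ given by
$$\varphi_1(u,v,t)=(u,(\rho(v),t)),\qquad
\varphi_2(u,v,t)=\Bigl(u,\ \frac{v-\langle u,v\rangle u}
{1+\langle u,v\rangle}+tu\Bigr).$$
They are diffeomorphisms from the sets $v\neq-v_0$ and $v\neq-u$ onto
$S^2\times\R^3$, and their inverses are rational. The map $\varphi_i$
sends the point of $\Gamma_i\times\{0\}$ with parameter $u$ to $(u,0)$.
So $\varphi_2^{-1}\varphi_1$ is an isomorphism between neighborhoods of
$\Gamma_1\times\{0\}$ and $\Gamma_2\times\{0\}$ in $S\times\R$, and it
respects the parametrizations.

Let $V'$ consist of two copies $V_1,V_2$ of $V$ whose $2$-spheres are
joined by a cylinder. On $V_i$ take the cocycle of
$f_i^*\xi\oplus\R$, and extend it along two thirds of the cylinder by
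the inclusion of $\Gamma_i\times\{0\}$. In the middle of the cylinder
use the transition map $\varphi_2^{-1}\varphi_1$. No triple
intersection arises, since $S$ meets only one member of the cover of
$Y$. We obtain a birational bundle on $V'$. The two $4$-cells and the
map $\beta\times\mathrm{id}$ into the cylinder define a map $S^4\to V'$
of class $[V_1]-[V_2]$. Let $\zeta$ be the pullback under this map.
\end{proof}

\section{Manifolds Of Dimension Four And Five}
We may assume that all manifolds are connected. Recall that the class
$\frac12p_1:BSpin\to K(\Z,4)$ is $8$-connected. So a spin bundle on a
complex of dimension at most five is stably trivial if this class
vanishes.

\begin{theorem}\label{four}
Every closed orientable $4$-manifold $M$ has a birational atlas.
\end{theorem}

\begin{proof}
Orient $M$ and let $\sigma$ be its signature. The class $w_2(M)$ has an
integral lift $c$ by \cite{HH}, and $c^2\equiv\sigma\pmod8$ by van der
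Blij's lemma \cite[Chapter II]{MH}. There are classes $x,y\in H^2(M)$
with
$$8xy=5(c^2-\sigma).$$
If $b_2(M)>0$ this follows from the unimodularity of the intersection
form. If $b_2(M)=0$ the right side is zero. Put $s=x+y$ and
$$a=3s,\quad x_1=s-c,\quad x_2=x_3=x_4=s,\quad x_5=x,\quad x_6=y.$$
Then $\gamma=c+4s$, and
$$\Phi=(c+4s)^2-36s^2+4\bigl((s-c)^2+3s^2+x^2+y^2\bigr)
=5c^2-8xy=5\sigma.$$
The class $\gamma$ reduces to $w_2(M)$, so Wu's formula gives
$x_i^2\equiv\gamma x_i\pmod2$. By Proposition \ref{lift} these classes
are induced by a map $f:M\to Y$. By Proposition \ref{classes} and the
signature theorem,
$$w_2(f^*\xi)=w_2(M),\qquad p_1(f^*\xi)=3\sigma=p_1(M).$$
Thus $TM-f^*\xi$ is spin and has $p_1=0$. As $H^4(M)$ has no torsion,
it is stably trivial. The bundle $f^*\xi$ is birational, and Theorem
\ref{extension} applies.
\end{proof}

In dimension five we need an integral form of Noether's congruence.

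\begin{lemma}\label{twelve}
On a closed stably complex $5$-manifold $M$ the class $c_1^2+c_2$ is
divisible by $12$ in $H^4(M)$.
\end{lemma}

\begin{proof}
By Poincar\'e duality it suffices to show that
$\langle(c_1^2+c_2)\alpha,[M]\rangle=0$ for every
$\alpha\in H^1(M;\Z/12)$. This number defines a homomorphism from the
complex bordism group $MU_5(B\Z/12)$ to $\Z/12$. The standard lens
spaces $L^{2r-1}$ represent generators of the reduced homology of
$B\Z/12$. So by the Atiyah--Hirzebruch spectral sequence the bordism
group is generated by $L^5$, $L^3\times\CP^1$ and the products
$L^1\times Z$, where $Z$ is $\CP^2$ or $\CP^1\times\CP^1$.

The total Chern class of $L^{2r-1}$ is $(1+x)^r$, where $x$ is the
first Chern class of the standard line bundle. On $L^5$ we get
$c_1^2+c_2=12x^2$. On $L^3\times\CP^1$ the total class is
$(1+2x)(1+2y)$, with $y$ the generator of $H^2(\CP^1)$, and we get
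$12xy$. On $L^1\times Z$ we get $12$ times the generator of $H^4(Z)$.
So the homomorphism vanishes.
\end{proof}

\begin{theorem}\label{five}
A closed $5$-manifold $M$ has a birational atlas in each of the
following cases:
\begin{enumerate}
\item $M$ is spin$^c$, that is, $M$ is orientable and $w_2(M)$ has an
integral lift;
\item $H_1(M)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The map $BU\to BSpin^c$ is $6$-connected, so $M$ has a stably
complex structure $\tau$. Let $c=c_1(\tau)$ and let $L$ be the line
bundle with first Chern class $c$. Since $\CP^2$ is the $5$-skeleton of
$\CP^\infty$, the bundle $L$ is induced by a map $g:M\to\CP^2$. As a
real bundle $g^*T\CP^2$ is stably isomorphic to $3L$, and hence to
$2L\oplus\bar L$. The total Chern class of the latter is $1+c-c^2$.
Therefore the stable class
$$\omega=\tau-(2L\oplus\bar L)$$
has $c_1(\omega)=0$ and $c_2(\omega)=c^2+c_2(\tau)$. By Lemma
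\ref{twelve}, $c_2(\omega)$ is divisible by $12$.

The maps $S^4\to K(\Z,4)$ and $c_2:BSU\to K(\Z,4)$ are $5$-connected
and $6$-connected respectively. So $\omega$ is the pullback of $12$
times a generator of $\widetilde K(S^4)$ by a map $u:M\to S^4$. The
underlying real class on $S^4$ has $p_1=\pm24$, and
$\widetilde{KO}(S^4)$ is detected by $p_1$. After composing $u$ with a
reflection if necessary, we conclude that $TM$ is stably isomorphic to
$$g^*T\CP^2\oplus u^*\zeta,$$
where $\zeta$ is the bundle of Proposition \ref{sphere}.

The map $(g,u):M\to\CP^2\times S^4$ is homotopic to a map into the
$5$-skeleton $\CP^2\vee S^4$. By Proposition \ref{formal} the bundle
$(T\CP^2\oplus\R)\vee\zeta$ on this wedge is birational of rank five.
Its pullback is stably isomorphic to $TM$, and Theorem \ref{extension}
applies.

(2) Let $Q=SU(3)/SO(3)$ be the Wu manifold, realized as the set of
symmetric matrices in $SU(3)$. The Cayley transform
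$A\mapsto(A+i)(A-i)^{-1}$ identifies an open subset of $Q$ with the set
of real symmetric matrices $A$ for which $\det(A+i)$ is real. This is
the quadric $\sigma_2(A)=1$, where $\sigma_2$ is the second elementary
symmetric function of the eigenvalues. Projection from one of its
points gives a chart of $Q$ which is rational and has a rational
inverse. The translates of this chart by $SU(3)$ form a birational
atlas on $Q$.

The manifold $Q$ is simply connected and not spin, and
$\pi_2(Q)=\Z/2$. Also $\pi_4(Q)=0$, because $\pi_4(SU(3))=0$ and
$\pi_3(SO(3))\to\pi_3(SU(3))$ is injective. So the obstructions to
lifting $w_2(M)$ through $w_2(Q):Q\to K(\Z/2,2)$ lie in the groups
$H^4(M;\pi_3(Q))\cong H_1(M;\pi_3(Q))$ and $H^5(M;\pi_4(Q))$, which are
zero. Let $f:M\to Q$ be a lift. Then $TM-f^*TQ$ is spin, and it is
stably trivial since $H^4(M)=0$. Apply Theorem \ref{extension}.
\end{proof}

\begin{remark}
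Theorem \ref{extension} has no upper bound on the dimension. What
confines our existence results to dimensions four and five is the
supply of birational bundles. We do not know how to construct them for
nonorientable $4$-manifolds in general, or for all simply connected
$6$-manifolds.
\end{remark}

\appendix
\section{Approximation By Birational Maps}
The following is a real form of the theorem of Anders\'en and L\'empert
\cite{AL}, and the proof is theirs.

\begin{proposition}\label{approx}
Let $n\geq2$. On each compact set, a diffeomorphism $G$ of $\R^n$ is a
$C^1$-limit of birational polynomial maps.
\end{proposition}

\begin{proof}
Call a vector field elementary if it has the form
$\lambda(x)^m\mu(x)\,v$, where $v$ is a constant vector, $\lambda$ is a
linear form with $\lambda(v)=0$, and $\mu$ is an affine function. For
an elementary field $P$ and small $\epsilon$, the polynomial map
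$x\mapsto x+\epsilon P(x)$ is birational. Indeed it preserves each line
parallel to $v$ and is an affine bijection on a general such line.

The elementary fields span all polynomial fields. Constant fields are
elementary. The homogeneous fields of degree $m+1$ form the sum of two
nonisomorphic irreducible representations of $GL_n(\R)$, one of which
consists of the fields of divergence zero. The span of the elementary
ones is invariant. It contains the field $\lambda^{m+1}v$, which has
divergence zero, and the field $\lambda^m\mu v$ with $\mu$ linear and
$\mu(v)\neq0$, which does not. So it is the whole space.

After composing with an affine map we may assume that $G(0)=0$ and
$dG_0=\mathrm{id}$. Then $G_r(x)=G(rx)/r$ is a smooth isotopy from the
identity to $G$. On a large ball, approximate its generating field in
the $C^2$ norm by one which is polynomial in $x$ and piecewise constant
in $r$. This reduces the problem to the flow of one polynomial field
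$P_1+\dots+P_l$ with elementary summands, on a compact set where the
flow exists for the time in question. The composition of the maps
$x\mapsto x+\epsilon P_i(x)$ agrees with the flow at time $\epsilon$ up
to an error $O(\epsilon^2)$ in the $C^1$ norm. Its iterates therefore
converge to the flow in $C^1$, by the convergence of Euler's method
applied to the differential equation together with its linearization.
\end{proof}

\end{document}
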